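# Stable sets of analytic gradients are unions of manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $p$ be an arbitrarily degenerate critical point of a real analytic function, and let $S(p)$ be the union of the gradient trajectories which tend to $p$. We prove that, for every $k$, the set $S(p)$ is a countable disjoint union of invariant $C^k$ submanifolds. In particular its Hausdorff dimension is an integer, and it has measure zero unless it has interior points. We deduce this from the recent non-oscillation theorem for gradients and a new stable manifold theorem, valid for the non-oscillating trajectories of any analytic vector field.

## 0. Introduction

Let $\xi$ be an analytic vector field on a real analytic manifold $M$ of dimension $n$, and let $\varphi_t$ be its flow. The *stable set* of a set $Z$ of zeros of $\xi$ is

$$S(Z)=\{x\in M;\ \varphi_\infty(x)=\lim_{t\to\infty}\varphi_t(x)\text{ exists and belongs to }Z\}.$$

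Suppose that $\xi=\nabla f$ is the gradient of an analytic function for an analytic Riemannian metric. By Łojasiewicz [Lo], every trajectory which stays in a compact set converges. The stable set of a nondegenerate critical point is a manifold. For a degenerate point, the first question towards a stratification of $S(p)$ is whether it is made of manifolds at all. To our knowledge it was not even known whether it can have fractional dimension, or positive measure and empty interior. Both happen for $C^\infty$ functions. We answer these questions in every dimension.

THEOREM A. *Let $Z$ be a subanalytic set of critical points of $f$, for instance a point, and let $1\le k<\infty$. Then $S(Z)$ is the disjoint union of countably many invariant $C^k$ submanifolds of $M$, on each of which $\varphi_\infty$ is of class $C^k$.*

COROLLARY.

1. *The Hausdorff dimension of $S(Z)$ equals its topological dimension.*
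2. *The set $S(Z)\setminus\operatorname{int}S(Z)$ is contained in countably many $C^k$ submanifolds of positive codimension. Thus $S(Z)$ has measure zero unless it has interior points.*
3. *The set $S(p)$ is a $C^k$ submanifold near each point of a relatively open dense subset.*
4. *If $M$ is compact, then $\varphi_\infty$ is $C^k$ outside a closed set of Hausdorff dimension at most $n-1$. This set contains the boundary of the stable set of each component of the critical locus.*

Call a trajectory tending to $p$ *non-oscillating* if it is eventually inside or eventually outside each subanalytic germ at $p$. Our main theorem does not require a gradient.

THEOREM B. *Let $\xi$ be any analytic vector field, $Z$ a subanalytic set of zeros of $\xi$, and $1\le k<\infty$. There are countably many locally invariant $C^k$ submanifolds $W\subset S(Z)$, on each of which $\varphi_\infty$ is $C^k$, whose union contains every non-oscillating trajectory tending to a point of $Z$.*

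To pass from Theorem B to Theorem A we use the solution of the finiteness conjecture formulated in [KMP, §2]. It is contained in a recent preprint, and it plays no role in the proof of Theorem B.

NON-OSCILLATION THEOREM (Ding [Di, Theorem 1.2]). *Every convergent trajectory of the gradient of an analytic function on an analytic Riemannian manifold is non-oscillating.*

We do not prove that the partition in Theorem A can be chosen finite, or that it satisfies the frontier condition.

Section 1 attaches a valued field to a non-oscillating curve. Section 2 gives examples and discusses earlier work. In Section 3 we state the proposition on which the induction runs.

Sections 4–6 supply the three tools: asymptotic expansions, a normal form for linear systems, and a comparison of trajectories. Theorem B is proved in Section 7, and Theorem A and the Corollary in Section 8.

*Notation and conventions.* Manifolds are second countable and submanifolds are embedded. A set is *locally invariant* if, with each point $x$, it contains $\varphi_t(x)$ for small $|t|$. Relations between germs at infinity, including $O$ and $o$, refer to large values of the variable.

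## 1. The field of a non-oscillating curve

For an open set $U\subset\mathbb R^n$ put $\Lambda_U(x)=2+|x|+\operatorname{dist}(x,\mathbb R^n\setminus U)^{-1}$. We use three properties of globally subanalytic sets and functions. For the first two see [DM]. The third is the preparation theorem of Parusiński [Pa] and Lion–Rolin [LR].

(S1) Finitely many sets and functions admit a compatible finite partition into analytic cells on which the functions are analytic. Each cell is mapped diffeomorphically onto an open set by a coordinate projection.

(S2) A continuous function $g$ on an open set $U$ satisfies $|g|\le\Lambda_U^C$ for some $C$.

(S3) The domain of a function $g(z,y)$, $y\in\mathbb R$, is a finite union of cells. Each is either the graph of a function of $z$, or a cell on which $y\ne\theta(z)$ and

$$g=c(z)\,|y-\theta(z)|^{q}\;\mathcal U\big(b_1(z)|y-\theta(z)|^{q_1},\dots,b_l(z)|y-\theta(z)|^{q_l}\big).\tag{1.1}$$

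Here the exponents are rational and all the functions are globally subanalytic. The arguments of $\mathcal U$ stay in a compact set near which $\mathcal U$ is analytic and nowhere zero.

Fix a *countable* collection of globally subanalytic sets with the following properties. It contains the semialgebraic sets defined over $\mathbb Q$. It is stable under Boolean operations, products and projections. For its members it contains one choice of the objects in (S1) and (S3). Any finite list of globally subanalytic sets lies in such a collection, obtained by repeating these operations countably many times. We call its members, and the maps whose graphs are members, *admissible*.

From now on a curve $\gamma(t)$ in $\mathbb R^n$ is *non-oscillating* if it is eventually inside or eventually outside each admissible set. The germs $g\circ\gamma$, with $g$ admissible, then form a real closed ordered field $K$, and each of them has a limit in $[-\infty,\infty]$. A tuple $u$ of elements of $K$ is again a non-oscillating curve, and we denote its field by $\langle u\rangle$. If $F=\langle u\rangle$ and $w\in K\setminus F$, every element of $F\langle w\rangle=\langle u,w\rangle$ has the form (1.1), with $y=w$ and $c,\theta,b_j\in F$.

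We call $u$ *generic* if it does not eventually lie in an admissible set of positive codimension. By (S1), $(u,w)$ is generic exactly when $u$ is generic and $w\notin\langle u\rangle$. All maximal generic tuples in $K$ have the same length, at most $n$.

A *neighborhood* of a generic curve is an admissible open set which eventually contains it. Every admissible condition which holds along such a curve holds on a neighborhood, and every admissible function is analytic on a neighborhood. In particular the partial derivatives $\partial/\partial u_i$ act on $\langle u\rangle$.

LEMMA 1.1. *A non-oscillating trajectory of an admissible analytic vector field $\xi$ eventually lies in an admissible analytic cell to which $\xi$ is tangent and in which the trajectory is generic.*

*Proof.* Take a cell of least dimension which eventually contains the trajectory. The points at which $\xi$ is tangent to it form an admissible set with the same property. By minimality this set contains a relatively open cell with that property. □

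LEMMA 1.2. *If $K$ has an unbounded element, there is $\rho\in K$, with $\rho>0$ and $\rho\to0$, such that each nonzero $h\in K$ satisfies $\rho^C\le|h|\le\rho^{-C}$ for some $C$.*

*Proof.* Start with the field of admissible constants and $\rho=1/2$, and adjoin the coordinates of $\gamma$ one at a time. Suppose that the inequalities hold in $F$. If they hold for all $w-\theta$ with $\theta\in F$, they hold in $F\langle w\rangle$ by (1.1). Otherwise some $\rho'=|w-\theta_0|^{\pm1}$ is smaller than every power of $\rho$. Each $w-\theta$ is then comparable to $w-\theta_0$ or to $\theta_0-\theta$, so $\rho'$ works for $F\langle w\rangle$. □

We call $\rho$ a *scale*. It defines a real valuation on $K$,

$$v(h)=\lim\frac{\log|h|}{\log\rho},\qquad v(0)=\infty .$$

The limit exists because $|h|$ is eventually on one side of each rational power of $\rho$. For a vector or a matrix, $v$ denotes the least value of the entries.

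If $\gamma$ is a generic trajectory, $K$ is closed under differentiation. Thus $\rho$ is eventually decreasing, and we may use $\sigma=-\log\rho$ as the parameter. Put $\partial=d/d\sigma$. Then

$$\partial^jh/h\to(-v(h))^j\qquad(h\ne0).\tag{1.2}$$

For $j=1$ this is l'Hôpital's rule. The general case follows by induction, since the derivative of a bounded element of $K$ tends to zero. In particular $v(\partial h)\ge v(h)$.

## 2. Examples and earlier results

*Example* 2.1. Let $C$ be a closed subset of the circle, and let $g\ge0$ be a smooth function vanishing exactly on $C$. In polar coordinates put

$$f=e^{-1/r}g(\theta)-e^{-2/r}.$$

The rays over $C$ are trajectories of $\nabla f$ tending to $0$. On any other trajectory $g(\theta)$ is positive and nondecreasing. If it tended to $0$, then $f$ would become positive while increasing to $f(0)=0$. So $S(0)$ is the cone over $C$, and Theorem A fails for smooth functions.

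*Example* 2.2. The system $\dot x=-x^2$, $\dot y=-axy$, $\dot a=0$ has the solutions $x=1/t$, $y=ct^{-a}$. Their exponents vary continuously, and we must put solutions with different exponents on one manifold. This is why we admit only countably many constants. For all but countably many values of $a$, the constant germ $a$ is generic, so it is treated as a coordinate which may be varied.

*Stable sets of gradients.* Moussu [Mu] proved that an invariant analytic curve passes through each critical point. Nowel and Szafraniec [NS] computed the Čech–Alexander cohomology of the space of trajectories tending to $p$. Szafraniec [Sz1], [Sz2] gave topological conditions under which there are infinitely many such trajectories, or $S(p)$ has interior points. These results do not describe the local structure of $S(p)$. The center-stable manifold theorem only places $S(p)$ inside a manifold, and says nothing when the Hessian vanishes.

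*General vector fields.* In dimension three, Alonso-González and Sanz [AS] stratify the local dynamics under nondegeneracy assumptions on a reduction of singularities. The closest result in arbitrary dimension is due to Le Gal and Sanz [LS, Theorem 2]. They show that the trajectories asymptotic to a half-branch of *one* formal invariant curve, not contained in the singular locus, form a topological manifold. They also ask about series with real exponents and transseries. Theorem B needs no formal curve and treats all non-oscillating asymptotic behaviors together, including continuous families of them.

On the algebraic side, Aschenbrenner, van den Dries and van der Hoeven [ADH] describe the transseries solutions of algebraic differential equations by finitely many successive constants. Their description does not involve the space of initial conditions.

## 3. Outline of the argument

A non-oscillating trajectory, defined for all $t\ge0$, is *slow* if every element of its field is $O(e^{\varepsilon t})$ for all $\varepsilon>0$. After a change of time, Theorem B will follow from the next statement.

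PROPOSITION 3.1. *Let $\xi$ be an admissible analytic vector field on an admissible open set $U\subset\mathbb R^n$. Let $h,g$ be admissible maps on $U$, let $Z$ be an admissible set, and let $k\ge1$. The slow trajectories along which $h$ tends to a point of $Z$ are covered by countably many locally invariant $C^k$ submanifolds $W\subset U$ such that:*

(a) *$\varphi_t$ is defined on $W$ for all $t\ge0$, and $h\circ\varphi_t$ converges locally uniformly to a $C^k$ map $W\to Z$;*

(b) *locally on $W$, the map $g\circ\varphi_t$ is $C^k$ for large $t$, and its $C^k$ norm is $O(e^{\varepsilon t})$ for all $\varepsilon>0$.*

The proof is by induction on $n$. Near a given trajectory we choose three groups of coordinates. The coordinates $a$ vary subexponentially in $\sigma$. The coordinates $m$ have independent exponential rates. The remaining ones have asymptotic expansions in $a$ and $m$ to every order.

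Up to an exponentially small error, $a$ follows a slow trajectory of a vector field in fewer variables. The induction hypothesis gives families of such trajectories. We lift them in two steps, first to the space of $(a,m)$ and then to $\mathbb R^n$. Every choice made on the way belongs to a countable set.

3.1. *The exponents.* The error in the equations for $a$ and $\log m$ has value at least $\delta$, and $N$ is the order at which the expansions are truncated. Each lifting uses two exponents $\omega\ll\nu$. The coefficients are bounded by $e^{\omega\sigma}$, the error is bounded by $e^{-4\nu\sigma}$, and the linearized equation has no rate in $[-4\nu,-\nu]$. In one lifting both exponents are small compared with $\delta$. In the other they are large, and it is essential that $\omega$ does not depend on $N$. The number $\varepsilon$, which measures the region where we work, is chosen last.

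## 4. Asymptotic expansions

In this section $\gamma=(x_1,\dots,x_n)$ is a generic non-oscillating trajectory with a scale $\rho$. The first lemma is standard in the valuation theory of o-minimal fields; compare [DL].

LEMMA 4.1. *There is a generic tuple $u=(a_1,\dots,a_d,m_1,\dots,m_r)$, with $m_1=\rho$ and all $m_j>0$, such that:*

1. *$v$ vanishes on the nonzero elements of $\kappa=\langle a\rangle$;*
2. *the numbers $\lambda_j=v(m_j)$ are independent over $\mathbb Q$, and $\lambda_1,\dots,\lambda_j$ span the value group of $\langle a,m_1,\dots,m_j\rangle$;*
3. *each nonzero $h\in K$ has a leading term $cm^q$, with $c\in\kappa$, $q\in\mathbb Q^r$ and $v(h-cm^q)>v(h)$.*

*Proof.* Take a maximal generic $a$ satisfying 1. If $v(h-c)=0$ for all $c\in\kappa$, then $(a,h)$ is generic and satisfies 1, by (1.1). Hence every $h$ with $v(h)\ge0$ has a *residue* $c\in\kappa$, with $v(h-c)>0$.

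Now adjoin positive elements with new values, starting from $\rho$. By (1.1) each adds just one dimension to the value group, and the tuple stays generic. So the process stops, at which point the $\lambda_j$ span the value group of $K$. Property 3 follows by taking the residue of $h/m^q$. □

Note that $d<n$. Put $L=\langle u\rangle$, $s_j=\log m_j$ and $y=(a,s)$. We regard admissible functions of $u$ as functions of $y$. For a neighborhood $V$ of $a$ and $\varepsilon>0$ let

$$\Omega_\sigma(V,\lambda,\varepsilon)=\{(a,s);\ a\in V,\ \Lambda_V(a)<e^{\varepsilon\sigma},\ |s+\sigma\lambda|<\varepsilon\sigma\}.$$

A property holds *on a region* if it holds on these sets for some $V,\varepsilon$ and all large $\sigma$. Along $\gamma$ we have $\Lambda_V(a)=e^{o(\sigma)}$ and $s+\sigma\lambda=o(\sigma)$. So, for any $c>0$, every region eventually contains the ball of radius $e^{-c\sigma}$ about $y(\sigma)$.

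LEMMA 4.2. *An admissible condition on $u$ which holds along $\gamma$ holds on a region.*

*Proof.* We use induction on the number $j$ of variables $m_1,\dots,m_j$ involved. The case $j=0$ is clear. By (S1) and induction it suffices to treat a condition $m_j<g$ or $m_j>g$, where $g>0$ depends on the earlier variables. By Lemma 4.1, $v(g)\ne\lambda_j$.

If $j=1$, the condition must be $m_1<g(a)$, and it follows from $g\ge\Lambda_V^{-C}$. If $j>1$, take a rational $\alpha$ strictly between $v(g)$ and $\lambda_j$. The inequality between $g$ and $m_1^\alpha$ holds on a region by induction. The inequality between $m_1^\alpha$ and $m_j$ holds as soon as $\varepsilon$ is small. □

LEMMA 4.3. *If $g\in L$, then $v(\partial g/\partial y_i)\ge v(g)$. Consequently, if $v(g)>\alpha$, then $g$ and any finite number of its derivatives are bounded by $e^{-\alpha\sigma}$ on a region.*

*Proof.* Otherwise there are rationals $\alpha_1<\alpha_2$ with $|\partial g/\partial y_i|>m_1^{\alpha_1}$ and $|g|<m_1^{\alpha_2}$ on a region. This contradicts the mean value theorem on a segment of length $e^{-c\sigma}$ from $y(\sigma)$, where $0<c<\alpha_2-\alpha_1$. The second assertion follows from Lemma 4.2. □

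A vector field $Y(y)$ with components in $L$ acts on $L$ as a derivation. By the chain rule and Lemma 4.3,

$$v(Yg-\partial g)\ge v(g)+v(Y-\partial y).\tag{4.1}$$

By (1.2), $\partial y$ has components in $K$ of nonnegative value. Let

$$Y_0=(A(a),B(a))$$

be its residue, and fix a rational $\delta\in(0,1)$ with $\delta<v(Y_0-\partial y)$. We have $B_1=-1$, and $B\to-\lambda$ along $\gamma$. The derivation $Y_0$ preserves each line $\kappa m^q$.

Let $R$ be the ring of finite sums of terms $cm^q$. Distinct monomials have distinct values, so the value of such a sum is the least value of its terms.

PROPOSITION 4.4. *For each $h\in K$ and each $N$ there is $\ell\in R$ with $v(h-\ell)\ge N$.*

We must exclude that the exponents in the expansion of $h$ accumulate at a finite value. We shall show that they would be roots of one polynomial. For series solutions of a polynomial differential equation this idea goes back to Grigoriev and Singer [GS].

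LEMMA 4.5. *Proposition 4.4 holds for $h\in L$.*

*Proof.* Let $\bar R$ be the closure of $R$ in $K$ for the valuation. It is a ring. Factoring out the leading term and using the binomial series shows that it contains $|h|^q$ for every nonzero $h\in\bar R$ and rational $q$.

Suppose that the arguments of $\mathcal U$ in (1.1) lie in $\bar R$. Expand $\mathcal U$ by Taylor's formula at their residues. The coefficients lie in $\kappa$, and the values of the remainders tend to infinity. So the resulting germ lies in $\bar R$. Adjoining $m_1,\dots,m_r$ successively to $\kappa$, we get $L\subset\bar R$ from (1.1). □

Put $\beta(h)=\sup_{\ell\in L}v(h-\ell)$. We have $\beta(h+h')\ge\min(\beta(h),\beta(h'))$, and $\beta(ch)=v(c)+\beta(h)$ for $c\in L$.

LEMMA 4.6. *Let $b\in\mathbb R$, and let $h_0,\dots,h_n\in K$ satisfy $\beta(h_i)\ge b$. Then $\beta(\sum c_ih_i)>b$ for some $c_i\in\kappa$, not all zero.*

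*Proof.* We prove by induction the same statement for $j+1$ elements of $F_j=\langle u,x_1,\dots,x_j\rangle$. It is trivial for $j=0$. Put $F=F_{j-1}$ and $w=x_j$. We may suppose $w\notin F$. The supremum $b'=\sup_{\theta\in F}v(w-\theta)$ is not attained, since the leading term of $w-\theta$ lies in $F$.

We claim that every $h\in F_j$ with $\beta(h)\ge b$ can be written as

$$h=h'+cw+e,\qquad h'\in F,\quad c\in L,\quad v(e)>b.\tag{4.2}$$

Write $h=g(w)$, suppressing the generators of $F$. There is an interval around $w$, with ends in $F\cup\{\pm\infty\}$, on which $g$ is analytic and $g'$ has the form (1.1). If $g'$ vanishes there, then $h\in F$. Otherwise let $c$ be the leading term of $g'(w)$.

Choose $\alpha<b'$ greater than $v(w-\theta)$ and than the values of the distances from $w$ to the finite ends. Let $w_1\in F$ satisfy $v(w-w_1)>\alpha$. Formula (1.1) gives $g'=c\,(1+O(\rho^{\delta'}))$ uniformly between $w_1$ and $w$, with $\delta'>0$ independent of $w_1$. So $e=h-g(w_1)-c(w-w_1)$ satisfies

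$$v(e)\ge v(c)+v(w-w_1)+\delta'.$$

If $b'=\infty$, we can make this greater than $b$. If $b'<\infty$, we can make it greater than $v(c)+b'$. In that case $v(h-\ell)<v(c)+b'$ for all $\ell\in F$, whence $b\le v(c)+b'<v(e)$. This proves (4.2).

Apply (4.2) to $h_0,\dots,h_j$ and drop the errors, which affect neither hypothesis nor conclusion. Thus $h_i=h_i'+c_iw$. If all the $c_i$ vanish, induction applies. Otherwise suppose that $c_0$ has the least value. The $j$ elements $h_i-(c_i/c_0)h_0$, $i\ge1$, lie in $F$ and have $\beta\ge b$. By induction a nontrivial combination of them over $\kappa$ has $\beta>b$. In it the coefficient of $h_0$ lies in $L$ and has nonnegative value. Replacing this coefficient by its residue preserves $\beta>b$. □

*Proof of Proposition* 4.4. Suppose that $b=\beta(h)<\infty$. Subtracting an element of $L$, we may assume $v(h)>b-\delta$. If $\ell\in L$ and $v(h-\ell)>b-\delta$, then $v(\ell)>b-\delta$, and (4.1) gives

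$$v(\partial^jh-Y_0^j\ell)\ge\min(v(h-\ell),b).$$

Thus $\beta(\partial^jh)\ge b$ for all $j$. By Lemmas 4.6 and 4.5 there are a nonzero polynomial $P$ over $\kappa$ and $\ell\in R$ with

$$v(P(\partial)h-\ell)>b.\tag{4.3}$$

Normalize $P$ so that the largest absolute value of a coefficient is $1$. The limits of its coefficients define a nonzero real polynomial $P_\infty$.

Let $T_i$ be the leading term of $h-T_1-\dots-T_{i-1}$, and put $\alpha_i=v(T_i)$. Then $b-\delta<\alpha_1<\alpha_2<\dots<b$. By (4.1) and (4.3), the element

$$P(Y_0)(T_1+\dots+T_i)-\ell\in R$$

has value greater than $\alpha_i$. For all but finitely many $i$, the sum $\ell$ has no term of value $\alpha_i$. Since $Y_0$ preserves each line $\kappa m^q$, it follows that $P(Y_0)T_i=0$ for these $i$. Divide by $T_i$ and pass to the limit, using (4.1) and (1.2). We get $P_\infty(-\alpha_i)=0$ for infinitely many $i$, which is absurd. □

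## 5. Linear systems

We need an approximate form of Turrittin's reduction [Tu], with a bound on the change of basis. The lattice in the proof is the saturated lattice of Gérard and Levelt [GL].

Let $h\mapsto h'$ be any derivation of $L$ such that $h'=O(h)$ for all $h$. For matrices $J$ and $G$, with $G$ invertible, put $G[J]=G^{-1}JG-G^{-1}G'$.

LEMMA 5.1. *There is an integer $e=e(n)$ with the following property. Let $J$ be a square matrix over $L$ of size at most $n$, with $J=O(\mu)$ and $1\le\mu\in L$. For each real $\eta>0$ there is an invertible $G$ over $L$ such that*

$$G^{\pm1}=O(\mu^e),\qquad G[J]=D+Q,\qquad |Q|\le\eta,$$

*where $D$ is block diagonal, with blocks $(\alpha)$ or $\begin{pmatrix}\alpha&\beta\\-\beta&\alpha\end{pmatrix}$.*

We call the limits in $[-\infty,\infty]$ of the entries $\alpha$ the *rates* of $D$.

*Proof.* We prove at the same time the statement over $L[i]$, with $D$ diagonal, by induction on the size $n$. Subtracting a scalar matrix, we may assume $\operatorname{tr}J=0$. Then $\operatorname{tr}G[J]=O(1)$ for every $G$.

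Let $\mathcal O$ be the valuation ring of bounded elements. A *lattice* in a vector space is a finitely generated $\mathcal O$-submodule which spans it. It is free. Put $\nabla x=x'-Jx$. For each standard basis vector $x_l$ let

$$\nabla^{k_l}x_l=\sum_{j<k_l}c_{lj}\nabla^jx_l$$

be the first linear relation, and put $p=\max_{l,j}(1,|c_{lj}|^{1/(k_l-j)})$. The vectors $p^{-j}\nabla^jx_l$, $j<k_l$, generate a lattice $\Gamma$ which is stable under $p^{-1}\nabla$, and $\mathcal O^n\subset\Gamma\subset\mu^n\mathcal O^n$. A basis of $\Gamma$ gives $G_0$ with $G_0^{\pm1}=O(\mu^n)$ and $J_0=G_0[J]=O(p)$.

If $p$ is bounded, $J_0$ has a limit. A constant conjugation, which may be taken rational over $\mathbb Q$ or $\mathbb Q[i]$, brings this limit arbitrarily close to a matrix of the required form. This settles the bounded case.

Suppose that $p\to\infty$. On any lattice stable under $p^{-1}\nabla$, the matrix of this operator has a limit. The characteristic polynomial of the limit does not depend on the lattice. Indeed, two lattices have bases which differ by a diagonal matrix $T$, and $T^{-1}T'=O(1)$.

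We use this remark twice. First, take $l$ for which the maximum defining $p$ is attained, and let $F$ be the span of the $\nabla^jx_l$. In the basis $p^{-j}\nabla^jx_l$ the limit is a companion matrix which is not nilpotent. So the limit is not nilpotent on the direct summand $\Gamma\cap F$ of $\Gamma$, and $\hat J=\lim J_0/p$ is not nilpotent. Second, $p=O(\mu)$, for otherwise $\mathcal O^n$ would be a stable lattice with limit zero.

Since $\hat J$ has trace zero, it has at least two distinct eigenvalues. Group the eigenvalues of $J_0/p$ according to their limits. The corresponding spectral projections converge to those of $\hat J$. So a change of basis over $L[i]$, bounded together with its inverse, brings the system to the form $\Delta+\Delta_1$. Here $\Delta$ is block diagonal, the blocks of $\lim\Delta/p$ have disjoint spectra, and $\Delta_1=O(1)$ is off-diagonal.

If $\Delta_1=O(p^{-j})$, the equation $\Delta T-T\Delta=-\Delta_1$ has a unique off-diagonal solution, and $T=O(p^{-j-1})$. Then

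$$(I+T)[\Delta+\Delta_1]=\Delta+(I+T)^{-1}(\Delta_1T-T')=\Delta+O(p^{-j-1}).$$

Repeat this until $j>2e(n-1)$, and apply the induction hypothesis to each block, with $p$ in place of $\mu$. The off-diagonal part still tends to zero. Thus $e(n)=n+e(n-1)$ works.

If $J$ is real, choose real bases for the real eigenvalues of $\hat J$ and conjugate bases for conjugate ones. The uniqueness of $T$ preserves this symmetry. Use the real statement on the real blocks and conjugate transformations on conjugate blocks. Finally, take real and imaginary parts of the conjugate basis vectors. □

## 6. Comparison of trajectories

We use the Lyapunov–Perron method, with parameters. Let $\Omega_\sigma$ be sets in a space with coordinates $y$, and let $w$ be a further, possibly empty, group of coordinates. The total dimension is at most $n$.

Consider vector fields $Y(y)$ and $X(y,w)$, and matrices $G(y)=\operatorname{diag}(G_1,G_2)$ and $D(y)=\operatorname{diag}(D_1,D_2)$, with blocks corresponding to $y$ and $w$. Put

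$$E(y)=X(y,0)-(Y(y),0),\qquad Q(y)=G^{-1}\big(dX(y,0)\,G-YG\big)-D,$$

where $YG$ is the derivative of $G$ along $Y$. For large $\sigma$ we assume that, on the ball of radius $e^{-\omega\sigma}$ about each point of $\Omega_\sigma\times\{0\}$, these objects are smooth and satisfy:

(H1) $X,Y,G,G^{-1},D$ and their derivatives up to order $k+3$ are bounded by $e^{\omega\sigma}$.

(H2) $E$ and its derivatives up to order $k+1$ are bounded by $e^{-4\nu\sigma}$.

(H3) $|Q|\le\omega$, and there is a fixed coordinate projection $P=\operatorname{diag}(P_1,P_2)$ commuting with $D$ such that

$$\langle D\zeta,\zeta\rangle\le-4\nu|\zeta|^2\ \text{ on }\operatorname{im}P,\qquad\langle D\zeta,\zeta\rangle\ge-\nu|\zeta|^2\ \text{ on }\ker P.$$

All trajectories in this section are defined for $\sigma\ge\sigma_0$. A $C^k$ family of them is *regular* if the map from the parameter to the point at time $\sigma_0$ is an immersion, and if the parameter derivatives of orders $1,\dots,k$ are $O(e^{\omega\sigma})$, locally uniformly.

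PROPOSITION 6.1. *There is $C_0=C_0(n,k)\ge1$ such that the following holds if $\nu\ge C_0\omega>0$ and $\sigma_0$ is large enough. To each trajectory $y(\sigma)\in\Omega_\sigma$ of $Y$ and each $\eta\in\operatorname{im}P_2$ with $|\eta|<1/2$ there corresponds a trajectory $\Psi(y,\eta)$ of $X$, at distance at most $e^{-2\nu\sigma}$ from $(y,0)$. Moreover:*

(i) *If $y$ runs through a regular $C^{k+1}$ family with parameter $p$, then $\Psi(y,\eta)$ is a regular $C^k$ family with parameter $(p,\eta)$.*

(ii) *Let $(\bar y,w)$ be a trajectory of $X$. Suppose that $|w|\le e^{-4\nu\sigma}$ and that $\Omega_\sigma$ contains the ball of radius $e^{-2\nu\sigma}$ about $\bar y(\sigma)$. Then $(\bar y,w)=\Psi(y,\eta)$ for some $y,\eta$.*

*Proof.* Call a quantity *moderate* if it is $O(e^{C\omega\sigma})$ with $C=C(n,k)$. We take $C_0$ large compared with the finitely many such $C$ which occur.

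Put $\|\zeta\|_\mu=\sup e^{\mu\sigma}|\zeta(\sigma)|$, where $2\nu\le\mu\le3\nu$. Along any curve in $\Omega_\sigma$, the equation $\zeta'=D\zeta+\psi$, with $P\zeta(\sigma_0)$ prescribed and $\|\psi\|_\mu<\infty$, has exactly one solution of finite norm. It is obtained by integrating $P\zeta$ from $\sigma_0$ and $(I-P)\zeta$ from infinity. By (H3),

$$\|\zeta\|_\mu\le e^{\mu\sigma_0}|P\zeta(\sigma_0)|+\tfrac2\nu\|\psi\|_\mu.\tag{6.1}$$

The curve $(y,0)+G(y)\zeta$ is a trajectory of $X$ exactly when

$$\zeta'=D(y)\zeta+H(y,\zeta),\tag{6.2}$$

where $H(y,0)=G^{-1}E$ and $\partial_\zeta H(y,0)=Q$. For $|\zeta|\le e^{-3\nu\sigma}$, the derivatives of $H$ up to order $k+2$ are moderate, and hence $|\partial_\zeta H|\le2\omega$. Impose

$$P\zeta(\sigma_0)=e^{-3\nu\sigma_0}(0,\eta).\tag{6.3}$$

By (6.1), the corresponding integral operator is a contraction of the unit ball of $\|\cdot\|_{3\nu}$. Its fixed point defines $\Psi(y,\eta)$.

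*Smoothness.* Let $\zeta^0=0,\zeta^1,\dots$ be the iterates, and put $\mu_j=3\nu-j\nu/(k+1)$. We may differentiate the integral formulas with respect to $(p,\eta)$, since each derivative of the propagator of $D$ costs a moderate factor. A derivative $\partial^\alpha$ of order $j\le k+1$ satisfies

$$(\partial^\alpha\zeta^{i+1})'=D\,\partial^\alpha\zeta^{i+1}+\partial_\zeta H\,\partial^\alpha\zeta^i+\dots$$

The omitted terms are bounded by moderate multiples of derivatives of $E$, and of derivatives of $\zeta^i,\zeta^{i+1}$ of orders $0,\dots,j-1$. By (6.1) and induction on $j$,

$$\|\partial^\alpha\zeta^{i+1}\|_{\mu_j}\le\tfrac12\|\partial^\alpha\zeta^i\|_{\mu_j}+\text{const},$$

locally uniformly in the parameters. So these norms are bounded independently of $i$. By the Arzelà–Ascoli theorem the fixed point is $C^k$, with derivatives $O(e^{-2\nu\sigma})$. This gives the bounds in (i).

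*Immersion.* Let a dot denote differentiation in a parameter direction which annihilates $\Psi$ at $\sigma_0$, and hence at all times. Put $\chi=G_1^{-1}\dot y$. Differentiating the first component $y+G_1(y)\zeta_1$ gives $|\chi+\dot\zeta_1|\le|\chi|/4$. So $\|\chi\|_{2\nu}<\infty$, and (6.3) gives $|P_1\chi(\sigma_0)|\le|\chi(\sigma_0)|/4$.

By (H2) and (H3), the variational equation of $Y$ gives $|\chi'-D_1\chi|\le2\omega|\chi|$. Now (6.1) forces $\chi=0$. Thus $\dot y=0$, so that $\dot p=0$. Then $\dot\zeta=0$ and $\dot\eta=0$. This proves (i).

*Proof of* (ii). We have $|\bar y'-Y(\bar y)|\le2e^{(\omega-4\nu)\sigma}$. Look for a trajectory of $Y$ in the form $y=\bar y+G_1(\bar y)\chi$. The equation is

$$\chi'=D_1(\bar y)\chi+\bar H(\sigma,\chi),$$

where $|\bar H(\sigma,0)|\le2e^{(2\omega-4\nu)\sigma}$, and $|\partial_\chi\bar H|\le2\omega$ for $|\chi|\le e^{-3\nu\sigma}$. At $\sigma_0$ impose

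$$P_1\chi=P_1\big(I-G_1(y)^{-1}G_1(\bar y)\big)\chi.\tag{6.4}$$

The right side vanishes at $\chi=0$ and has Lipschitz constant at most $1/4$. So (6.1) again gives a contraction, and its fixed point has $\|\chi\|_{3\nu}\le1/4$ for large $\sigma_0$. In particular $y(\sigma)\in\Omega_\sigma$.

Now $\zeta=G(y)^{-1}(\bar y-y,w)$ lies in the unit ball of $\|\cdot\|_{3\nu}$ and solves (6.2). By (6.4) and the bound on $w$, it satisfies (6.3) with $|\eta|<1/2$. The uniqueness of the fixed point gives (ii). □

## 7. Proof of the main theorem

*Proof of Proposition* 3.1. We use induction on $n$, for all $k$ at once. The case $n=0$ is trivial.

Let $\gamma$ be a slow trajectory along which $h$ tends to a point of $Z$. We shall choose finitely many admissible objects and rational numbers. From these choices alone we construct countably many locally invariant manifolds with (a) and (b), and we show that one of them meets $\gamma$. This is enough, because there are only countably many possible choices. The preimages of the manifolds by the $\varphi_t$, $t\in\mathbb Q$, still satisfy (a) and (b), and they cover all the trajectories in question.

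*Step 1. Coordinates.* By Lemma 1.1 and induction we may assume that $\gamma$ is generic. We may replace $U$ by any neighborhood of $\gamma$, so we take $h$ and $g$ analytic on $U$.

Suppose first that all elements of $K$ are bounded. Then $\gamma$ converges to a point of $U$, which must be a zero of $\xi$. Since $1/|\xi|$ cannot be unbounded, $\gamma$ is constant. By genericity, $\xi=0$ and $h\in Z$ on a neighborhood, which we take as $W$.

Otherwise choose a scale and a tuple $(a,m)$ as in Section 4. Complete the tuple to a maximal generic one. On a neighborhood of $\gamma$ this is an admissible analytic change of coordinates, so we may write $x=(a,m,z)$.

Put $\tau=-\xi m_1/m_1$. Along $\gamma$ it equals $d\sigma/dt$. It is positive, and it tends to zero because $\gamma$ is slow. Replace $h$ by $(h,\tau)$ and $Z$ by $Z\times\{0\}$. Let $h_0(a)$ be the residue of $h$. After decreasing $\delta$ and shrinking $U$,

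$$\tau>0,\qquad|h-h_0(a)|\le m_1^\delta\qquad\text{on }U.\tag{7.1}$$

In the parameter $\sigma$, the curve $\gamma$ is a trajectory of $\xi/\tau$.

*Step 2. The approximate invariant manifold.* For a large integer $N$, Proposition 4.4 gives $\Phi(y)$, with components in $L$, such that $v(z-\Phi)\ge N$. Put $w=z-\Phi(y)$. Let $X$ be $\xi/\tau$ in the coordinates $(y,w)$, and let $Y(y)$ be the $y$-component of $X(y,0)$. The $s_1$-components of $X$, $Y$ and $Y_0$ all equal $-1$.

There is an integer $\omega_0\ge1$, *independent of $N$*, with the following property. For each large $N$ there is a region such that, on the balls of radius $e^{-\omega_0\sigma}$ about the points of $\Omega_\sigma\times\{0\}$,

$$x\in U,\qquad\Lambda_U(x)\le e^{\omega_0\sigma},\tag{7.2}$$

and $X$, $x(y,w)$ and their derivatives up to order $k+3$ are bounded by $e^{\omega_0\sigma}$.

Indeed, $\Lambda_U(\gamma)\le\rho^{-C}$ for some integer $C$. For $N>C$ the condition $\Lambda_U(a,m,\Phi)\le m_1^{-C-1}$ holds along $\gamma$, and hence on a region. Also $v(\Phi)\ge\min(v(z),0)$, so Lemma 4.3 bounds the derivatives of $\Phi$ with an exponent independent of $N$. These two facts give (7.2) on small enough balls. Then (S2) bounds the derivatives of $X$.

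Along $\gamma$ we have $X(y,w)=(\partial y,\partial w)$, and both $w$ and $\partial w$ have value at least $N$. The mean value theorem gives

$$v(Y-\partial y)\ge N-\omega_0,\qquad v(E)\ge N-\omega_0.\tag{7.3}$$

By (4.1) and (1.2), both $Y$ and $Y_0$ are derivations of $L$ to which Lemma 5.1 applies.

*Step 3. The hypotheses for the pair $(Y,X)$.* Apply Lemma 5.1 to the two diagonal blocks of $dX(y,0)$, with the derivation $Y$, $\mu=\rho^{-\omega_0}$ and $\eta=1/2$. We obtain $G_1,G_2,D_1,D_2$.

Multiply $G_2$ by $m_1^{(2e+2)\omega_0}$, which adds a constant scalar to $D_2$. The upper right block of $Q$ now tends to zero. The lower left block of $dX(y,0)$ consists of derivatives of $E$. So by (7.3) the lower left block of $Q$ also tends to zero when $N$ is large.

Put $\omega=(3e+3)\omega_0$. Fix $N$ large enough for all of the above, and greater than $4\cdot5^nC_0\omega+\omega_0$. Here $C_0$ is valid in Proposition 6.1 for both $k$ and $k+1$. The $n+1$ intervals

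$$[-4\nu,-\nu],\qquad\nu=5^jC_0\omega,\quad0\le j\le n,$$

are disjoint, so one of them contains no rate of $D$. Choose this $\nu$, and let $P$ be the projection on the blocks with rate less than $-4\nu$. By (7.3) and Lemmas 4.2 and 4.3, hypotheses (H1)–(H3) hold on a region.

*Step 4. The hypotheses for the pair $(Y_0,Y)$.* Now $Y$ plays the role of $X$, there are no coordinates $w$, and $k$ is replaced by $k+1$. Both fields have nonnegative value, and $v(Y-Y_0)\ge\delta$.

Choose a rational $\omega'>0$ with $4\cdot5^nC_0\omega'<\delta$. Apply Lemma 5.1 to $dY$, with the derivation $Y_0$, $\mu=1+|dY|$ and $\eta=\omega'$. The resulting $G^{\pm1}$ and $D$ have nonnegative value. Choose $\nu'=5^jC_0\omega'$ as in Step 3. Again (H1)–(H3) hold on a region, now with exponents $\omega',\nu'$. We may also require $|dh_0|\le e^{\omega'\sigma}$ there.

Choose $V$ and a rational $\varepsilon\in(0,\omega'/3)$ so that all these estimates hold on $\Omega_\sigma(V,\lambda,4\varepsilon)$, with $A,B,h_0$ analytic on $V$. Take a rational vector $q$ with $|q-\lambda|<\varepsilon/2$, and put

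$$\Omega^j_\sigma=\Omega_\sigma(V,q,j\varepsilon),\qquad j=1,2,3.$$

For large $\sigma$, the balls of radius $e^{-\omega'\sigma}$ about points of $\Omega_\sigma^j$ lie in $\Omega_\sigma^{j+1}$ for $j=1,2$. Fix a large integer $\sigma_0$. Proposition 6.1 gives a map $\Psi'$ for $(Y_0,Y)$ on $\Omega^1_\sigma$, and a map $\Psi$ for $(Y,X)$ on $\Omega^2_\sigma$. They can be composed.

*Step 5. The reduced trajectory.* For large $\sigma_0$ we may apply Proposition 6.1(ii) twice. This gives

$$\gamma=\Psi(\Psi'(y^0),\eta),$$

where $y^0=(b,s^0)$ is a trajectory of $Y_0$ in $\Omega^1_\sigma$, within $2e^{-2\nu'\sigma}$ of the $y$-component of $\gamma$. Thus $b$ is a trajectory of $A$ in $V$. Also $s_1^0=-\sigma$, since $s_1^0+\sigma$ is constant and tends to zero.

For every neighborhood $V'$ of $a$ we have $\Lambda_{V'}(a)=e^{o(\sigma)}$. So $b$ eventually lies in $V'$, and $\Lambda_{V'}(b)=e^{o(\sigma)}$. Hence $b$ is non-oscillating. By (S2) it is slow, and each admissible function has the same limit along $a$ and $b$. In particular $(h_0,B)$ tends along $b$ to a point of the admissible set

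$$Z'=Z\times\{\beta\in\mathbb R^r;\ |\beta+q|<\varepsilon/2\}.$$

*Step 6. The families.* Since $d<n$, the induction hypothesis applies to $A$ on $V$. Use it with order $k+2$, with the set $Z'$, and with the maps $(h_0,B)$ and $(a,B,\Lambda_V)$ in the roles of $h$ and $g$. Let $W_0$ be any of the resulting manifolds.

For $p\in W_0$ let $b_p$ be the trajectory of $A$ with $b_p(\sigma_0)=p$. Consider the trajectories of $Y_0$

$$y_{p,c}(\sigma)=\Big(b_p(\sigma),\ c+\int_{\sigma_0}^\sigma B(b_p)\Big),\qquad c\in\mathbb R^r,\quad c_1=-\sigma_0.$$

By (a) and (b) for $W_0$, they lie in $\Omega_\sigma^1$ for large $\sigma$, locally uniformly in $(p,c)$. So the parameters for which they lie in $\Omega_\sigma^1$ for all $\sigma\ge\sigma_0$ form an open set. On this set they form a regular $C^{k+2}$ family.

Applying Proposition 6.1(i) twice, we get a regular $C^k$ family

$$\Psi(\Psi'(y_{p,c}),\eta),\qquad\pi=(p,c,\eta).$$

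Write it as $x(\sigma,\pi)$ in the coordinates of $U$. By Step 5, $\gamma$ belongs to one of these countably many families.

As in Step 5, $m_1=e^{-\sigma}$ on each member. So $\pi\mapsto x(\sigma_0,\pi)$ is an immersion into the hypersurface $m_1=e^{-\sigma_0}$, which is transverse to $\xi$. Hence $(t,\pi)\mapsto\varphi_t(x(\sigma_0,\pi))$ is an immersion near $t=0$. Its restrictions to countably many small open sets give locally invariant submanifolds $W$, one of which meets $\gamma$.

*Step 7. Properties* (a) *and* (b). By (7.1) and the bound on $dh_0$,

$$|h(x(\sigma,\pi))-h_0(b_p(\sigma))|\le e^{-\delta\sigma}+2e^{(\omega'-2\nu')\sigma}.$$

So $h(x(\sigma,\pi))$ converges locally uniformly to a $C^k$ function of $p$ with values in $Z$. In particular $\tau\to0$. The time for $\xi$ is

$$t(\sigma,\pi)=\int_{\sigma_0}^\sigma\frac{d\sigma'}{\tau(x(\sigma',\pi))},$$

and $t/\sigma\to\infty$ locally uniformly. This gives (a).

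By (7.2), (S2) and the differential equation, the functions $x$, $g(x)$ and $t$ are $O(e^{C\sigma})$ for some $C$, together with their derivatives in $(\sigma,\pi)$ up to order $k$. Since $\partial t/\partial\sigma\ge1$ for large $\sigma$, bounds of the same kind hold for the inverse function $\sigma(t,\pi)$. They therefore hold for $g(x(\sigma(t,\pi),\pi))$. As $\sigma=o(t)$, this gives (b). □

*Proof of Theorem* B. The constant trajectories are covered by a partition of $Z$ into analytic manifolds.

Cover $M$ by countably many coordinate boxes in which $\xi$ and $Z$ are globally subanalytic. In each box choose an admissible collection containing them. Let $\gamma$ be a nonconstant non-oscillating trajectory tending to a point of $Z$ in one of the boxes. By Lemma 1.1 it is generic in an admissible cell tangent to $\xi$.

Since $1/|\xi|$ is unbounded along $\gamma$, there is a scale $\rho$. On a neighborhood of $\gamma$ in the cell, $\rho$ is analytic and positive, and $\xi\rho<0$. The field

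$$\hat\xi=-\frac{\rho^2}{\xi\rho}\,\xi$$

is a positive multiple of $\xi$ with $\hat\xi(1/\rho)=1$. So $\gamma$, as a trajectory of $\hat\xi$, is defined for all large times and is slow.

Apply Proposition 3.1 to $\hat\xi$, with $h=g$ the inclusion of the cell in the box. The orbit of each point of a resulting manifold tends to a point of $Z$. That point is a zero of $\xi$, so the time for $\xi$ is also infinite. Thus these manifolds lie in $S(Z)$, and $\varphi_\infty$ is $C^k$ on them.

There are countably many choices of the box, the cell, $\rho$ and the neighborhood. The preimages of all the resulting manifolds by the $\varphi_t$, $t\in\mathbb Q$, form the required family. □

## 8. The gradient case

*Proof of Theorem* A. An analytic function has countably many critical values, so we may assume that $f$ takes a single value $f_0$ on $Z$. The set $Z$ is a countable disjoint union of analytic manifolds, and these are invariant. It remains to partition $S(Z)\setminus Z$, on which $f<f_0$ and $\nabla f\ne0$.

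By the Non-oscillation Theorem, the manifolds $W$ of Theorem B cover $S(Z)$. Since $\nabla f$ is tangent to $W$, each $W\cap\{f=c\}$ with $c<f_0$ is a $C^k$ submanifold. Every nonconstant trajectory in $S(Z)$ meets one of them with $c$ rational.

Cover these submanifolds by countably many $C^k$ embedded closed cubes $I_j\subset\{f=c_j\}$, each contained in one of them. Let $\hat I_j$ be the union of the trajectories through $I_j$. Then $I_i\cap\hat I_j$ is closed. Indeed, the flow carries any cube continuously to each higher level below $f_0$. So the intersection is a preimage of $I_j$ if $c_i\le c_j$, and is the intersection of $I_i$ with a continuous image of $I_j$ otherwise.

From each open face of $I_i$, including its interior, remove $\bigcup_{j<i}\hat I_j$. We obtain countably many $C^k$ submanifolds of regular parts of level sets. Each nonconstant trajectory in $S(Z)$ meets exactly one of them.

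The flow maps an open subset of $(\text{regular part of a level set})\times\mathbb R$ diffeomorphically onto the union of the trajectories through that regular part. So the trajectories through each of our submanifolds form an embedded invariant $C^k$ submanifold, and $\varphi_\infty$ is $C^k$ on it. □

*Proof of the Corollary.* By Theorem A, $S(Z)$ is a countable union of embedded closed $C^k$ cubes. Both its Hausdorff and its topological dimension equal the largest dimension of a cube, which gives 1. The manifolds of dimension $n$ are open in $M$, which gives 2.

For 3, consider the points of a small closed ball about $p$ whose trajectories stay in $\{f\le f(p)\}$. They form a closed set. On it $\varphi_\infty$ is continuous, by Łojasiewicz's estimate of the length of trajectories; see [Lo] or [KMP, §1]. Hence $S(p)$ is closed in this ball, and by invariance it is locally closed in $M$. By Baire's theorem the interiors, relative to $S(p)$, of the cubes have dense union. Near a point of such an interior which is not on the boundary of its cube, $S(p)$ is a $C^k$ submanifold.

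For 4, apply Theorem A to the whole critical locus, whose stable set is $M$. The map $\varphi_\infty$ is $C^k$ on the union of the manifolds of dimension $n$. The complement is closed and is a countable union of manifolds of smaller dimension. Where $\varphi_\infty$ is continuous, the critical component containing the limit is locally constant. So the boundaries of the stable sets of these components lie in that complement. □
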